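\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbD}{\mathbb{D}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bdel}{\overline{\partial}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\ric}{\mathrm{ric}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{pro}{Proposition}[section]
\newtheorem{teo}[pro]{Theorem}
\newtheorem{lema}[pro]{Lemma}
\theoremstyle{definition}
\newtheorem{rema}[pro]{Remark}

\title{Einstein metrics on symplectic four-manifolds of non-K\"ahler type}
\author{Claude}
\date{Autonomous unpublished manuscript}

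\begin{document}

\begin{abstract}
We construct closed symplectic four-manifolds which carry Einstein metrics and are not homotopy equivalent to any compact complex surface. They are surface bundles over surfaces, obtained as covers of a product of hyperbolic surfaces branched along one holomorphic and one anti-holomorphic graph. The Einstein metrics have negative scalar curvature and holonomy $\mathrm{SO}(4)$, and for each of the two orientations they are conformal to an almost K\"ahler metric. The proof localises the principle that Einstein deformations of a negative K\"ahler-Einstein metric are governed by complex deformations, and applies it to two complex structures of opposite orientation on different parts of the same space.

\medskip
\noindent
2020 {\it Mathematics Subject Classification}: Primary 53C25; Secondary 32Q20, 53C15, 57K43.

\noindent{\it Keywords}: Einstein four-manifold, symplectic form, negative K\"ahler-Einstein metric, complex deformation, branched cover, surface bundle.
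\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{intro}
Let $(X^4,g)$ be a closed Einstein manifold, $\ric^g=Eg$, and suppose that $X$ also carries a symplectic form. This paper is concerned with the question whether $X$ must then be diffeomorphic to a K\"ahler surface. We allow that surface to have either orientation.

The question has a sharper form, in which the two structures are related. A closed self-dual $2$-form $\omega$ without zeros is symplectic, and is the fundamental form of an almost K\"ahler structure with metric $2^{-1/2}|\omega|_g\,g$. When such a form exists we call $g$ {\it conformally almost K\"ahler}. One can then ask whether a conformally almost K\"ahler Einstein metric on a closed four-manifold must be conformally K\"ahler.

\begin{rema}\label{known}
\begin{itemize}
\item[(i)] For $E\geq 0$ the first question was answered positively by LeBrun \cite{LeB09}: the manifold is diffeomorphic to a del Pezzo, K3, Enriques, abelian or hyperelliptic surface. This left the case $E<0$.
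\item[(ii)] The second question has a positive answer when $W^+(\omega,\omega)>0$ everywhere \cite{LeB15}. When $|\omega|$ is constant, Goldberg's conjecture \cite{Gol} predicts that $\omega$ is parallel, and Sekigawa \cite{Sek} proved this for $E\geq0$.
\item[(iii)] Closed Einstein four-manifolds with $E<0$ which are not locally K\"ahler include hyperbolic manifolds, Anderson's Dehn fillings \cite{And} and the branched covers of Fine and Premoselli \cite{FP}; see \cite{LeB26} for a survey. We know of no symplectic form on any of them. The new Einstein metrics of \cite{BL,CS,LS,Oz} have $E>0$, so (i) applies to them.
\end{itemize}
\end{rema}

We answer both questions in the negative.

\begin{teo}\label{main}
There are infinitely many pairwise non-commensurable closed oriented four-manifolds $X$ with the following properties.
\begin{itemize}
\item[(i)] $X$ carries an Einstein metric $g$ with $\ric^g=-g$ and holonomy $\mathrm{SO}(4)$.
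\item[(ii)] The metric $g$ is conformally almost K\"ahler for both orientations. In particular $X$ is symplectic with either orientation.
\item[(iii)] No finite cover of $X$, including $X$ itself, is homotopy equivalent to a compact complex surface.
\item[(iv)] $X$ is a surface bundle over a surface and has non-zero signature.
\end{itemize}
There are also surface bundles of signature zero which satisfy {\rm (i)--(iii)}.
\end{teo}

As far as we know these are the first closed symplectic Einstein four-manifolds which are not diffeomorphic to K\"ahler surfaces.

The manifolds are finite covers of explicit orbifolds. In section \ref{arith} we attach to each large prime $p\equiv1 \pmod{24}$ a closed hyperbolic surface $\Sigma=\Sigma_p$ with a free, orientation reversing, isometric involution $\sigma$. The graphs
$$D_+:=\{(z,z):z\in\Sigma\},\qquad D_-:=\{(z,\sigma z):z\in\Sigma\}$$
are disjoint. Let $\cO_p(m_+,m_-)$ be the orbifold with underlying space $\Sigma\times\Sigma$ and cone angles $2\pi/m_\pm$ along $D_\pm$.

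\begin{teo}\label{main-orb}
Let $m_+,m_-\geq2$ be integers. For all sufficiently large primes $p\equiv1\pmod{24}$ the orbifold $\cO_p(m_+,m_-)$ carries a metric $g$ with $\ric^g=-g$. Moreover $g$ admits a closed self-dual $2$-form and a closed anti-self-dual $2$-form, both without zeros.
\end{teo}

\subsection{Role of the two complex structures}\label{role}
Let $(g,J)$ be K\"ahler-Einstein with $E<0$ on a compact manifold. Nagy \cite{N2} has shown that, up to third order, the Einstein equation near $g$ separates according to type with respect to $J$. The $J$-invariant part of a deformation is determined by inverting the Einstein operator. The $J$-anti-invariant part follows the deformation theory of $J$, and the first obstruction is the class of a Kodaira-Spencer bracket. The first order case goes back to Koiso \cite{Koi}, and the second order case is in \cite{N1}. In \cite{N2} this is evidence for the conjecture that Einstein deformations of $g$ stay K\"ahler.

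We use the same separation to produce Einstein metrics which are not K\"ahler. The identities behind it are local, so the complex structure may change from one region to another. This can be arranged because the product metric on $\Sigma\times\Sigma$ is K\"ahler-Einstein for both $J_+=(j,j)$ and $J_-=(j,-j)$, where $j$ is the complex structure of $\Sigma$. The surface $D_+$ is $J_+$-holomorphic and $D_-$ is $J_-$-holomorphic. Near each of them the cone angle can therefore be created by K\"ahler methods, and when they are far apart the two K\"ahler-Einstein metrics nearly agree with the product in between.

We arrange the construction so that the relevant complex deformation spaces vanish. The higher order obstructions of \cite{N2} then do not arise, and only the first order form of the separation enters the estimates.

\subsection{Key ideas and outline of proofs}\label{key}
Let $\bbD$ be the hyperbolic disc. The model near $D_\pm$ is the $m$-fold cover $\Omega_m$ of $\bbD\times\bbD$ branched along the diagonal, with $m=m_\pm$. In section \ref{model} we equip it with a complete K\"ahler-Einstein metric $g_m$ which is exponentially asymptotic to the product. We also write down a closed anti-self-dual form for $g_m$ without zeros. The remaining steps are as follows.
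\begin{itemize}
\item[$\bullet$] We work equivariantly for a finite group $G$ such that $\Sigma/G$ is a fixed triangle orbifold. This removes the Teichm\"uller deformations of $\Sigma$. Together with Selberg's eigenvalue bound it gives a spectral gap for the Einstein operator of the product, uniformly in $p$ (Proposition \ref{gap-prod}).
\item[$\bullet$] On the model, the type decomposition turns a square integrable infinitesimal Einstein deformation into a deformation of the complex structure. The latter is trivial because the diagonal has negative normal bundle (Theorem \ref{gap-model}).
\item[$\bullet$] In section \ref{solve} the two gaps are combined by a partition of unity, and the approximate metric is corrected to an Einstein one. The same estimates for $1$-forms produce the symplectic forms.
\item[$\bullet$] In section \ref{top} we show that a complex surface homotopy equivalent to a finite cover would yield holomorphic maps between two Riemann surfaces with non-zero degrees of opposite signs.
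\end{itemize}

Branching over holomorphic graphs only is the construction of Kodaira \cite{Kod} and Atiyah \cite{At}. The scheme of inserting a model metric in a wide tube around a branch locus is due to Gromov and Thurston \cite{GT}. It was carried out for Einstein metrics by Fine and Premoselli \cite{FP}, and for K\"ahler-Einstein metrics on branched covers of ball quotients by Guenancia and Hamenst\"adt \cite{GH}. Gluing K\"ahler pieces of opposite orientations was studied in the Ricci-flat setting by Brendle and Kapouleas \cite{BK}, who found it to be obstructed there.

\subsection{Concluding remarks}
We do not claim that the forms in Theorem \ref{main-orb} have constant length, so Goldberg's conjecture itself is not decided here. Our examples are aspherical, and the method says nothing about simply connected symplectic manifolds. Without the triangle group symmetry one expects a finite dimensional obstruction on the Teichm\"uller space of $\Sigma/\sigma$, which it would be interesting to compute.

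\section{Preliminaries}\label{prel}
For any Riemannian metric $g$ we write $\Delta_E=\nabla^\star\nabla-2\mathring{R}$ for the Einstein operator on symmetric $2$-tensors, with the convention $\mathring{R}g=\ric^g$. The Hodge Laplacian on $1$-forms is $\Delta=\nabla^\star\nabla+\Ric$. We treat the two operators together: $P$ stands for either of them, and $q_g(t):=\la Pt,t\ra_{L^2}$.

If $\sum_i\rho_i^2=1$ and $t$ has compact support, then
\begin{equation}\label{ims}
q_g(t)=\sum_i q_g(\rho_it)-\sum_i\int|d\rho_i|^2|t|^2 .
\end{equation}
If $g$ has bounded curvature and $g'$ is $\varepsilon$-close to $g$ in $C^2$ on the support of $t$, with $\varepsilon$ small, then
\begin{equation}\label{compare}
q_{g'}(t)\geq(1-C\varepsilon)q_g(t)-C\varepsilon\Vert t\Vert_{L^2}^2 .
\end{equation}

Tensors on an orbifold are smooth invariant tensors in the uniformising charts. As on manifolds, completeness implies that our Laplace type operators are essentially self-adjoint, and that $L^2$ harmonic forms are closed and coclosed.

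\subsection{Facts from K\"ahler geometry}
Let $(g,J)$ be K\"ahler with $\ric^g=-g$. The operator $\Delta_E$ preserves the splitting $h=h^++h^-$ of a symmetric tensor into $J$-invariant and $J$-anti-invariant parts. The tensor $h^+$ corresponds to the real $(1,1)$-form $h^+(J\cdot,\cdot)$. The tensor $h^-$, seen as a $J$-antilinear endomorphism, corresponds to a $(0,1)$-form with values in $T^{1,0}$. Write $\Box=\bdel\,\bdel^\star+\bdel^\star\bdel$. The following identities are local.

\begin{pro}[\cite{Koi}, {\cite[12.92--12.93]{Besse}}]\label{koiso}
Under these identifications $\Delta_E$ acts on $h^+$ as $dd^\star+d^\star d+2$, and on $h^-$ as a positive constant multiple of $\Box$.
\end{pro}

We put $d^c=i(\bdel-\partial)$, so that $dd^c=2i\partial\bdel$. On a K\"ahler surface with K\"ahler form $\omega$, a real $(1,1)$-form $\beta$ is anti-self-dual exactly when $\beta\wedge\omega=0$. We will use the following existence result.

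\begin{teo}[Cheng-Yau \cite{CY}]\label{chengyau}
Let $(\Omega,\omega_0)$ be a complete K\"ahler surface with bounded geometry of all orders, and let $f$ be bounded together with all its covariant derivatives. There is a unique function $\varphi$, bounded together with all its covariant derivatives, such that $\omega_0+dd^c\varphi$ is uniformly equivalent to $\omega_0$ and
$$(\omega_0+dd^c\varphi)^2=e^{2\varphi+f}\omega_0^2 .$$
\end{teo}

\subsection{A family of arithmetic surfaces}\label{arith}
Let $\mathfrak{o}$ be a maximal order in the quaternion algebra of discriminant $6$ over $\bbQ$. Let $\Gamma^*$ be its normaliser modulo $\bbQ^\times$. This is a cocompact discrete subgroup of $\mathrm{PGL}_2(\bbR)=\mathrm{Isom}(\bbD)$. We need the following classical facts; see \cite{Elk,Voi} for (a) and (b).
\begin{itemize}
\item[(a)] The orientation preserving subgroup $\Gamma\subset\Gamma^*$ has index two and is the $(2,4,6)$ triangle group. Every element of $\Gamma^*$ is represented by an element of $\mathfrak{o}$ of reduced norm $\pm1,\pm2,\pm3$ or $\pm6$.
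\item[(b)] For primes $p\geq5$ we have $\mathfrak{o}/p\mathfrak{o}\cong M_2(\bbF_p)$, and the group $\mathfrak{o}^1$ of norm one units maps onto $\mathrm{SL}_2(\bbF_p)$.
\item[(c)] The quotient of $\bbD$ by the kernel of this last map has first non-zero Laplace eigenvalue at least $\frac{3}{16}$. This is Selberg's theorem combined with the Jacquet-Langlands correspondence, see \cite{Ber}.
\end{itemize}
Conjugation on $\mathfrak{o}/p\mathfrak{o}$ defines a homomorphism $\Gamma^*\to\mathrm{PGL}_2(\bbF_p)$. Let $\Gamma^*_p$ be its kernel, and set
$$\Gamma_p:=\Gamma\cap\Gamma_p^*,\qquad \Sigma=\Sigma_p:=\bbD/\Gamma_p,\qquad G:=\Gamma/\Gamma_p .$$

\begin{lema}\label{surfaces}
Let $p$ run through the primes congruent to $1$ modulo $24$.
\begin{itemize}
\item[(i)] The number $\ell_p:=\inf\{\mathrm{dist}(z,\gamma z):z\in\bbD,\ 1\neq\gamma\in\Gamma_p^*\}$ tends to infinity.
\item[(ii)] For large $p$, $\Sigma$ is a closed hyperbolic surface with $\lambda_1(\Sigma)\geq\frac3{16}$. It has a free, orientation reversing, isometric involution $\sigma$ which commutes with $G$.
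\end{itemize}
\end{lema}
\begin{proof}
(i) Since $\Gamma_p^*$ is normal in $\Gamma^*$, we may take $z$ in a fixed compact fundamental domain of $\Gamma^*$. Only finitely many $\gamma\neq1$ in $\Gamma^*$ move such a point by less than a given amount. Each of them acts non-trivially on $\mathfrak{o}$, hence on $\mathfrak{o}/p\mathfrak{o}$ for large $p$.

(ii) By (i) the group $\Gamma_p^*$ acts freely for large $p$. The surface in (c) covers $\Sigma$, which gives the eigenvalue bound. The numbers $-1,2,3$ are squares modulo $p$, so by (a) and (b) both $\Gamma^*$ and $\Gamma$ have image $\mathrm{PSL}_2(\bbF_p)$. Hence $\Gamma_p^*$ contains an orientation reversing element. Let $\sigma$ be the generator of $\Gamma_p^*/\Gamma_p\cong\bbZ_2$. It commutes with $G$ because $[\Gamma,\Gamma_p^*]\subseteq\Gamma\cap\Gamma_p^*$.
\end{proof}

The group $G$ acts diagonally on $\Sigma\times\Sigma$. The isometry $\iota:=\id\times\sigma$ commutes with this action, reverses the orientation, and exchanges $D_+$ and $D_-$.

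\subsection{Products of hyperbolic surfaces}
Let $K$ be the canonical bundle of a surface of curvature $-1$. For a compactly supported section $t$ of $K^j$, commuting derivatives gives
\begin{equation}\label{bochner}
\Vert\nabla t\Vert_{L^2}^2=2\Vert\nabla^{0,1}t\Vert_{L^2}^2+j\Vert t\Vert_{L^2}^2 .
\end{equation}
Recall also that $\Vert df\Vert^2_{L^2}\geq\frac14\Vert f\Vert_{L^2}^2$ for compactly supported functions on $\bbD$.

Put $Y_1:=(\bbD\times\bbD)/\Gamma$, for the diagonal action and the product metric. If $\mathcal F$ is a fundamental domain for $\Gamma$ in $\bbD$, then both $\mathcal F\times\bbD$ and $\bbD\times\mathcal F$ are fundamental domains for $Y_1$. Integral identities and inequalities on $\bbD$ can therefore be applied on $Y_1$ in either variable.

\begin{pro}\label{gap-prod}
There is $c_0>0$, independent of $p$, such that the product metric has the following properties.
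\begin{itemize}
\item[(i)] $q(t)\geq c_0\Vert t\Vert_{L^2}^2$ for all compactly supported $t$ on $Y_1$.
\item[(ii)] $q(t)\geq c_0\Vert t\Vert_{L^2}^2$ for all $G$-invariant $t$ on $\Sigma\times\Sigma$.
\item[(iii)] Let $\mu$ be an $L^2$ form of type $(0,1)$ on $Y_1$ with values in $T^{1,0}$. If $\bdel\mu=0$ in the sense of distributions, then $\mu=\bdel V$ for an $L^2$ vector field $V$.
\end{itemize}
\end{pro}
\begin{proof}
Let $g_{(1)},g_{(2)}$ be the metrics of the factors, and let $\nabla_1,\nabla_2$ be the derivatives along them. Symmetric tensors split into parallel summands: multiples of $g_{(1)}$ and of $g_{(2)}$, mixed tensors, and trace-free tensors on one factor. On these $\mathring R$ equals $-1$, $0$ and $1$ respectively. Thus $\Delta_E\geq2$ on summands of the first kind, and $\Delta_E\geq1$ on mixed tensors by \eqref{bochner} with $j=1$.

The trace-free summands, and the two summands of the bundle of $1$-forms, are pull-backs of $K^j$ from one factor, with $j=2$ and $j=1$ respectively. On them $P=\nabla^\star\nabla-j$. If the factor is the first one, say, then \eqref{bochner} gives
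\begin{equation}\label{q-prod}
q(t)=2\Vert\nabla_1^{0,1}t\Vert_{L^2}^2+\Vert\nabla_2t\Vert_{L^2}^2 .
\end{equation}

(i) On $Y_1$ the last term in \eqref{q-prod} is at least $\frac14\Vert t\Vert_{L^2}^2$.

(ii) Write $t=t_0+t_1$, where $t_0$ is the average of $t$ over the second factor. This splitting is orthogonal for the $L^2$ product and for $q$, and $q(t_1)\geq\frac3{16}\Vert t_1\Vert^2_{L^2}$. The section $t_0$ is $G$-invariant, so it is a section of $K^j$ over $\bbD/\Gamma$. A sphere with three cone points has no non-zero holomorphic differentials of degree $1$ or $2$. Hence $q(t_0)\geq c\Vert t_0\Vert_{L^2}^2$, with $c>0$ depending only on $\Gamma$.

(iii) The bundle is the sum of the four bundles $\Lambda_a^{0,1}\otimes T_b^{1,0}$, where $a,b\in\{1,2\}$ label the factors. On each of them $\Box$ is the sum of the non-negative Dolbeault Laplacians in the two variables. If $a=b$, the Laplacian in the other variable acts on functions and is at least $\frac18$. If $a\neq b$, the Laplacian in the variable $b$ acts on sections of $K^{-1}$ and is at least $\frac12$ by \eqref{bochner}. So $\Box$ is invertible on $L^2$, and we take $V=\bdel^\star\Box^{-1}\mu$.
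\end{proof}

\section{The K\"ahler-Einstein model}\label{model}
Let $\theta_a=-dd^c\log(1-|z_a|^2)$, $a=1,2$, be the area forms of the factors of $\bbD\times\bbD$, and set
$$\theta:=\theta_1+\theta_2,\qquad\alpha:=\theta_1-\theta_2 .$$
Away from the diagonal we use the function
$$x:=\log\frac{|z_1-z_2|^2}{(1-|z_1|^2)(1-|z_2|^2)}=\log\sinh^2\Big(\tfrac12\mathrm{dist}(z_1,z_2)\Big).$$
On $\{x\geq0\}$ the form $dx$ is bounded together with all its covariant derivatives, and $|dx|$ is bounded from below. We have $dd^cx=\theta$. Moreover
$$\frac{\partial x}{\partial z_1}=\frac{1-\bar z_1z_2}{(z_1-z_2)(1-|z_1|^2)},\qquad\frac{|1-\bar z_1z_2|^2}{|z_1-z_2|^2}=1+e^{-x},$$
and symmetrically in $z_2$. Hence $dx\wedge d^cx\wedge\theta_a=(1+e^{-x})\,\theta_1\wedge\theta_2$ for $a=1,2$.

To a function $y=y(x)$ we associate the closed $(1,1)$-form
$$\Theta(y):=d(y\,d^cx)=y\,\theta+y'\,dx\wedge d^cx .$$
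The preceding formulas give
\begin{equation}\label{wedge}
\Theta(y)\wedge\Theta(v)=\big(yv+(1+e^{-x})(yv)'\big)\theta^2,\qquad\Theta(y)\wedge\alpha=0 .
\end{equation}

Fix $m\geq2$ and consider the complex surface
$$\Omega_m:=\{(z_1,z_2,\zeta)\in\bbD\times\bbD\times\bbC:\zeta^m=z_1-z_2\},$$
with coordinates $(z_1,\zeta)$. We pull back functions and forms from $\bbD\times\bbD$ without changing notation. A M\"obius transformation multiplies $z_1-z_2$ by a nowhere vanishing holomorphic function, so the diagonal action of $\mathrm{PSL}_2(\bbR)$ lifts to $\Omega_m$. Let $L$ be the group of all lifts, an extension of $\mathrm{PSL}_2(\bbR)$ by $\bbZ_m$. Its orbits are the level sets of the smooth function
$$s:=e^{x/m}=|\zeta|^2\big((1-|z_1|^2)(1-|z_2|^2)\big)^{-1/m}.$$
Restricting to the disc $\{z_1=0\}$ shows that the smooth $L$-invariant functions are the smooth functions of $s\in[0,\infty)$.

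If $y$ is such a function, then $\Theta(y)=y|_{s=0}\,\theta+dd^cF(s)$ with $F$ smooth. Thus $\Theta(y)$ extends smoothly to $\Omega_m$, and its restriction to the curve $\{\zeta=0\}$ is that of $y|_{s=0}\,\theta$.

\subsection{Existence and asymptotics}
\begin{pro}\label{KE}
There is a complete $L$-invariant K\"ahler metric $g_m$ on $\Omega_m$ with $\ric^{g_m}=-g_m$ and bounded geometry. Its K\"ahler form $\omega_m$ has the following properties.
\begin{itemize}
\item[(i)] $\omega_m=\Theta(y)$ for a positive smooth function $y$ of $s$, and $\omega_m\geq c\,\theta$ for some $c>0$.
\item[(ii)] On $\{x\geq0\}$ we have $\omega_m=\theta+dd^c\varphi(x)$, where $\varphi^{(k)}(x)=O(e^{-3x/4})$ for every $k\geq0$.
\end{itemize}
\end{pro}
\begin{proof}
Let $b=\frac{m+1}{2m}<1$. Choose a smooth non-decreasing function $y_0(x)$ which equals $b+s$ for $x\ll0$ and equals $1$ for $x\geq0$. Let $\psi_0$ be its primitive with $\psi_0=x$ for $x\geq0$, and put $\omega_0=\Theta(y_0)$.

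We have $\omega_0\geq b\,\theta$. Near $\{\zeta=0\}$ we have $\omega_0=b\,\theta+m\,dd^cs$, which is positive definite. So $\omega_0$ is a complete $L$-invariant K\"ahler form. It has bounded geometry, because $L$ acts cocompactly on $\{x\leq1\}$ and $\omega_0=\theta$ on $\{x\geq0\}$.

Define $f$ by $e^f\omega_0^2=e^{2(\psi_0-x)}\theta^2$. Then $f=0$ for $x\geq0$. For $x\ll0$, equation \eqref{wedge} gives
$$\frac{\omega_0^2}{\theta^2}=s^{1-m}\Big(y_0^2s^{m-1}+\tfrac2m\,y_0(1+s^m)\Big),\qquad e^{2(\psi_0-x)}=\mathrm{const}\cdot s^{1-m}e^{2ms}.$$
Hence $f$ is a smooth function of $s$, and Theorem \ref{chengyau} applies. The solution $\varphi$ is $L$-invariant by uniqueness. Put
$$\omega_m:=\omega_0+dd^c\varphi=\Theta(y_0+\varphi').$$
Off the curve we have $\omega_m=dd^c(\psi_0+\varphi)$ and $\omega_m^2=e^{2(\psi_0+\varphi-x)}\theta^2$. The Ricci form is therefore $-\theta-dd^c(\psi_0+\varphi-x)=-\omega_m$.

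The function $y=y_0+\varphi'$ equals $b$ at $s=0$. It is positive elsewhere because $\omega_m=y\,\theta$ on $\ker\partial x$. This proves (i).

For $x\geq0$ the Monge-Amp\`ere equation reads
\begin{equation}\label{ode}
(1+\varphi')^2+2(1+e^{-x})(1+\varphi')\varphi''=e^{2\varphi},
\end{equation}
and all derivatives of $\varphi$ are bounded. Choose $x_n\to\infty$ with $\varphi(x_n)\to\limsup_{x\to\infty}\varphi$. A subsequence of the translates $\varphi(x_n+\cdot)$ converges smoothly on compact sets to a function with a maximum at $0$. Evaluating the limit of \eqref{ode} at $0$ gives $\limsup\varphi\leq0$. In the same way $\liminf\varphi\geq0$. Thus $\varphi\to0$, and $\varphi'\to0$ by interpolation.

Now write \eqref{ode} as $A_2\varphi''+A_1\varphi'-A_0\varphi=0$, where
$$A_2=2(1+e^{-x})(1+\varphi'),\qquad A_1=2+\varphi',\qquad A_0=\frac{e^{2\varphi}-1}{\varphi}.$$
All three coefficients tend to $2$, so $A_2-A_1-A_0<0$ for large $x$. There $e^{-x}$ is a supersolution, and the maximum principle gives $|\varphi|\leq Ce^{-x}$. Interpolation with the bounded higher derivatives proves (ii).
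\end{proof}

\subsection{An anti-self-dual form without zeros}
By \eqref{wedge} the closed form $\alpha$ is anti-self-dual for $g_m$. It vanishes along $\{\zeta=0\}$, but this can be corrected explicitly.

\begin{lema}\label{asd}
Let $y$ be as in Proposition \ref{KE} and put $v:=\big((1+e^x)\,y\big)^{-1}$. The form $\alpha+\Theta(v)$ is smooth, closed, $L$-invariant and anti-self-dual on $(\Omega_m,g_m)$. Its length is bounded from below by a positive constant. Moreover $v^{(k)}(x)=O(e^{-x})$ as $x\to\infty$, for every $k\geq0$.
\end{lema}
\begin{proof}
Since $e^x=s^m$, the function $v$ is a positive smooth function of $s$. Thus $\Theta(v)$ is smooth and has no zeros on $\{\zeta=0\}$. The decay of $v$ follows from Proposition \ref{KE}(ii).

From $yv=(1+e^x)^{-1}$ we get $yv+(1+e^{-x})(yv)'=0$. So $\Theta(v)$ is anti-self-dual by \eqref{wedge}. It is orthogonal to $\alpha$, since both forms are anti-self-dual and $\Theta(v)\wedge\alpha=0$. Therefore
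$$|\alpha+\Theta(v)|^2=|\alpha|^2+|\Theta(v)|^2 .$$
As $\alpha$ has no zeros off the curve, this is a positive continuous function of $s\in[0,\infty)$. It has a positive limit as $s\to\infty$.
\end{proof}

\section{Deformation theory of the model}\label{rigid}
Let $\hat\Gamma\subset L$ be the preimage of $\Gamma$, and put $Y_m:=\Omega_m/\hat\Gamma$. This is a complete K\"ahler-Einstein orbifold on which $s$ is proper. Its open subset $\{s>0\}$ is the complement of the diagonal in $Y_1$.

We first show that $Y_m$ has no square integrable infinitesimal complex deformations.

\begin{lema}\label{vanish}
Let $\mu$ be an $L^2$ form of type $(0,1)$ on $Y_m$ with values in $T^{1,0}$. If $\Box\mu=0$, then $\mu=0$.
\end{lema}
\begin{proof}
The form $\mu$ is smooth, and completeness gives $\bdel\mu=0$ and $\bdel^\star\mu=0$. We use the coordinates $(z_1,w)$ on $\bbD\times\bbD$, where $w=z_1-z_2=\zeta^m$. Then
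$$\partial_\zeta=m\zeta^{m-1}\partial_w,\qquad d\bar\zeta=\frac{d\bar w}{m\bar\zeta^{m-1}} .$$
Regard $\mu$ as a form on the complement of the diagonal in $Y_1$. Its coefficients are $O(|w|^{1/m-1})$, hence locally square integrable. At infinity $g_m$ is equivalent to the product metric. Therefore $\mu\in L^2(Y_1)$.

The equation $\bdel\mu=0$ holds across the diagonal in the sense of distributions. Indeed, a cut-off function at $|w|\sim\varepsilon$ has gradient bounded in $L^2_{\mathrm{loc}}$, while the $L^2$ norm of $\mu$ on the support of that gradient tends to zero. By Proposition \ref{gap-prod}(iii) we get $\mu=\bdel V$ with $V\in L^2(Y_1)$. The field $V$ is smooth off the diagonal. We claim that it lifts to a smooth vector field on $\Omega_m$.

Near a point of $\{\zeta=0\}$ choose a smooth $\bbZ_m$-invariant vector field $U$ of type $(1,0)$ with $\bdel U=\mu$. It descends to a continuous vector field whose $\partial_w$-component vanishes on the diagonal. The difference $V-U$ is holomorphic off the diagonal and locally $L^2$, so it extends holomorphically.

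It follows that $V$ is continuous, and that its normal component along the diagonal is holomorphic, being locally that of $V-U$. This component is a $\Gamma$-invariant holomorphic section of the normal bundle, which is $K^{-1}$. It vanishes because $\Gamma$ is cocompact.

Hence $V-U=a_1\partial_{z_1}+a_2\,w\,\partial_w$ with $a_1,a_2$ holomorphic. This lifts to the holomorphic field $a_1\partial_{z_1}+\frac1m a_2\,\zeta\,\partial_\zeta$, and the claim follows.

So $V$ is a smooth $L^2$ vector field on $Y_m$ with $\bdel V=\mu$. By completeness, $\Vert\mu\Vert^2_{L^2}=\la V,\bdel^\star\mu\ra_{L^2}=0$.
\end{proof}

\begin{teo}\label{gap-model}
There is $c_m>0$ such that $q_{g_m}(t)\geq c_m\Vert t\Vert_{L^2}^2$ for every compactly supported symmetric $2$-tensor or $1$-form $t$ on $Y_m$.
\end{teo}
\begin{proof}
Both operators are non-negative; for $\Delta_E$ this is Proposition \ref{koiso}. By Proposition \ref{gap-prod}(i), Proposition \ref{KE}(ii) and \eqref{compare}, we have $q_{g_m}(t)\geq\frac12c_0\Vert t\Vert^2_{L^2}$ whenever $t$ is supported outside a sufficiently large compact set. By \eqref{ims} and Rellich's lemma, the spectrum of $P$ below $\frac12c_0$ is then discrete. It is enough to show that $P$ has no $L^2$ kernel.

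Let $h\in L^2$ satisfy $\Delta_Eh=0$. Proposition \ref{koiso} shows that $h^+=0$ and that $h^-$ is $\Box$-harmonic. Hence $h^-=0$ by Lemma \ref{vanish}.

Let $\xi$ be a real $L^2$ harmonic $1$-form. Its $(1,0)$-part is $L^2$ and harmonic, hence holomorphic. A $\bbZ_m$-invariant holomorphic $1$-form on $\Omega_m$ is of the form $a_1(z_1,\zeta^m)dz_1+a_2(z_1,\zeta^m)\zeta^{m-1}d\zeta$. It is therefore the pull-back of a holomorphic form on $\bbD\times\bbD$. We obtain an $L^2$ holomorphic $1$-form on $Y_1$. This is harmonic for the product metric, so it vanishes by Proposition \ref{gap-prod}(i).
\end{proof}

\section{Solving the Einstein equation}\label{solve}
Fix $m_+,m_-\geq2$ and a large number $R$. Define $r>0$ by $\sinh^2(r/2)=e^{R+2}$, and let $p$ be any prime as in Lemma \ref{surfaces} with $\ell_p>2r$. In this section $c$ and $C$ denote positive constants which depend neither on $R$ nor on $p$.

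\subsection{The approximate solution}
The bound on $\ell_p$ and the triangle inequality have two consequences. First, $\{x<R+2\}/\Gamma_p$ embeds in $\Sigma\times\Sigma$ as a neighbourhood $N_+$ of $D_+$; here the diagonal is included as $\{x=-\infty\}$. Second, $N_+$ is disjoint from the neighbourhood $N_-:=\iota(N_+)$ of $D_-$. We write $x_+=x$ on $N_+$ and $x_-=x\circ\iota$ on $N_-$.

The charts of $\cO:=\cO_p(m_+,m_-)$ over $N_+$ are given by $\Omega_{m_+}$. Over $N_-$ they are given by $\Omega_{m_-}$ followed by $\iota$. The group $G$ acts on $\cO$, and we give $\cO$ the product orientation.

Let $\chi$ be a smooth function with $\chi=1$ on $(-\infty,0]$ and $\chi=0$ on $[1,\infty)$, and put $\chi_R(x)=\chi(x-R)$. Let $g_{m,R}$ be the K\"ahler metric on $\Omega_m$ which equals $g_m$ on $\{x\leq R\}$ and has K\"ahler form $\theta+dd^c(\chi_R\varphi)$ on $\{x\geq0\}$. Define a $G$-invariant metric on $\cO$ by
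$$g_R:=\begin{cases}g_{m_+,R}&\text{on }N_+,\\ \iota^\star g_{m_-,R}&\text{on }N_-,\\ \text{the product metric}&\text{elsewhere.}\end{cases}$$
These metrics have uniformly bounded geometry in the orbifold charts. By Proposition \ref{KE}(i) the first projection $\pr_1:\cO\to\Sigma$ is uniformly Lipschitz.

Let $H^k$ be the Sobolev space of $G$-invariant tensors of a given type, with the normalised norm
$$\Vert t\Vert_k^2:=\frac1{|G|}\sum_{j\leq k}\int_{\cO}|\nabla^jt|^2\,\mathrm{vol}_{g_R}.$$

\begin{lema}\label{basic}
For each $k\geq0$ the following hold.
\begin{itemize}
\item[(i)] On any unit ball, the ordinary Sobolev norm of order $k$ of $t\in H^k$ is at most $C\Vert t\Vert_k$. In particular $\Vert t\Vert_{C^k}\leq C\Vert t\Vert_{k+3}$.
\item[(ii)] $\Vert\ric^{g_R}+g_R\Vert_k\leq Ce^{-R/4}$.
\end{itemize}
\end{lema}
\begin{proof}
(i) If a unit ball meets its image under an element of $G$, that element moves the projection of the centre to $\Sigma$ by at most $C$. The number of elements of $\Gamma$ which move a point of $\bbD$ by at most $C$ is bounded independently of the point. So the $|G|$ translates of the ball overlap with bounded multiplicity. All of them carry the same integral, which proves the first claim. The second follows from the local Sobolev embedding.

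(ii) The tensor is supported in the shells $\{R\leq x_\pm\leq R+1\}$. There it is $O(e^{-3R/4})$ together with its derivatives, by Proposition \ref{KE}(ii). A hyperbolic disc of radius $\varrho$ has area $4\pi\sinh^2(\varrho/2)$. Hence the volume of a shell, divided by $|G|$, is at most $Ce^R$.
\end{proof}

\begin{pro}\label{invert}
For large $R$ the operator $P:H^{k+2}\to H^k$ of the metric $g_R$ is invertible, and its inverse has norm at most $C=C(k)$.
\end{pro}
\begin{proof}
Choose functions $\rho_\pm$ of $x_\pm$, equal to $1$ on $\{x_\pm\leq R/2\}$ and supported in $\{x_\pm\leq R\}$, and a function $\rho_0$, all smooth, such that
$$\rho_0^2+\rho_+^2+\rho_-^2=1,\qquad|d\rho_i|\leq C/R .$$
Let $t$ be smooth and $G$-invariant.

The tensors $\rho_+t$ and $\iota^\star(\rho_-t)$ descend to compactly supported tensors on $Y_{m_+}$ and $Y_{m_-}$. On their supports the metric is the model metric, and all integrals are divided by the same factor $|G|$ in passing to the quotient. So Theorem \ref{gap-model} applies to them.

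The tensor $\rho_0t$ is a $G$-invariant tensor on $\Sigma\times\Sigma$. On its support $g_R$ differs from the product metric by $O(e^{-3R/8})$ in $C^2$. So Proposition \ref{gap-prod}(ii) and \eqref{compare} apply to it.

Now \eqref{ims} gives $q_{g_R}(t)\geq(c-CR^{-2})\Vert t\Vert^2_{L^2}$. For large $R$ the self-adjoint elliptic operator $P$ is thus invertible on invariant tensors, with $\Vert t\Vert_0\leq C\Vert Pt\Vert_0$. Summing local elliptic estimates gives $\Vert t\Vert_{k+2}\leq C(\Vert Pt\Vert_k+\Vert t\Vert_0)$, which completes the proof.
\end{proof}

\subsection{The Einstein metric}
We use the Bianchi gauge, as in \cite{Biq}. Write $\beta^gh=\delta^gh+\frac12d\,\tr_gh$, and let $\delta^{\star_g}$ be the symmetrised covariant derivative on $1$-forms.

\begin{teo}\label{einstein}
For large $R$ there is a smooth $G$-invariant tensor $h$ with $\Vert h\Vert_7\leq Ce^{-R/4}$ such that $g=g_R+h$ satisfies $\ric^g=-g$.
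\end{teo}
\begin{proof}
For small $h\in H^7$ put $g=g_R+h$ and
$$\Phi(h):=\ric^g+g+\delta^{\star_g}\beta^{g_R}h\ \in H^5 .$$
By the formula for the variation of the Ricci tensor \cite[1.174]{Besse},
$$d\Phi_0(h)=\tfrac12\Delta_Eh+\tfrac12\big((\Ric^{g_R}+\id)\circ h+h\circ(\Ric^{g_R}+\id)\big).$$
By Lemma \ref{basic} the second term has operator norm $O(e^{-R/4})$. Proposition \ref{invert} then shows that $d\Phi_0:H^7\to H^5$ has a uniformly bounded inverse.

The remainder $\mathcal N(h):=\Phi(h)-\Phi(0)-d\Phi_0(h)$ satisfies
$$\Vert\mathcal N(h)-\mathcal N(h')\Vert_5\leq C\big(\Vert h\Vert_7+\Vert h'\Vert_7\big)\Vert h-h'\Vert_7$$
for $h,h'$ in a ball of fixed small radius. Indeed, this inequality holds for the local norms on each unit ball, by bounded geometry. We bound its first factor by Lemma \ref{basic}(i) and sum the squares over a covering of bounded multiplicity.

Since $\Vert\Phi(0)\Vert_5\leq Ce^{-R/4}$, the contraction principle yields a solution of $\Phi(h)=0$ with $\Vert h\Vert_7\leq Ce^{-R/4}$. It is smooth by elliptic regularity. It is small in $C^2$, so $\ric^g<0$.

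Put $\xi=\beta^{g_R}h$ and apply $\beta^g$ to $\Phi(h)=0$. The contracted Bianchi identity gives
$$0=2\beta^g\delta^{\star_g}\xi=\nabla^\star\nabla\xi-\Ric^g\xi .$$
Integrating against $\xi$ shows that $\xi=0$. Hence $\ric^g=-g$.
\end{proof}

\subsection{The symplectic forms}
\begin{pro}\label{symplectic}
Let $g=g_R+h$, where $h$ is smooth and $G$-invariant with $\Vert h\Vert_7\leq Ce^{-R/4}$. If $R$ is large, then $g$ admits a closed self-dual $2$-form without zeros.
\end{pro}
\begin{proof}
Let $v$ be the function of Lemma \ref{asd} for $m=m_-$. Since $\iota^\star\alpha=\theta$, the formula
$$\omega_R:=\begin{cases}\text{the K\"ahler form of }g_{m_+,R}&\text{on }N_+,\\ \iota^\star\big(\alpha+\Theta(\chi_Rv)\big)&\text{on }N_-,\\ \theta&\text{elsewhere}\end{cases}$$
defines a smooth, closed, $G$-invariant form on $\cO$. It is uniformly bounded together with its derivatives.

Outside the shell $\{R\leq x_-\leq R+1\}$ the form $\omega_R$ is self-dual for $g_R$, hence coclosed, and $|\omega_R|\geq c$. On $N_-$ this follows from Lemma \ref{asd}, because $\iota$ reverses the orientation. On the shell the pair $(g_R,\omega_R)$ differs from the product metric and its parallel form $\theta$ by $O(e^{-3R/4})$, with all derivatives.

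Arguing as in Lemma \ref{basic}(ii) and using the bound on $h$, we obtain
$$\Vert d^{\star_g}\omega_R\Vert_4\leq Ce^{-R/4}.$$
We also see that the $g$-self-dual part of $\omega_R$ has length at least $c$ when $R$ is large.

The Hodge Laplacians of $g$ and $g_R$ on $1$-forms differ by $O(e^{-R/4})$ as operators $H^6\to H^4$. By Proposition \ref{invert} we can solve
$$\Delta^g\xi=-d^{\star_g}\omega_R,\qquad\Vert\xi\Vert_6\leq Ce^{-R/4}.$$
The function $d^{\star_g}\xi$ is harmonic with zero mean, so it vanishes. Therefore $\omega_R+d\xi$ is harmonic for $g$. Its self-dual part is harmonic too, hence closed. That part has no zeros for large $R$, because $\Vert d\xi\Vert_{C^0}\leq Ce^{-R/4}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-orb}]
Fix $R$ large enough for the results of this section, for both orders of the pair $(m_+,m_-)$. By Lemma \ref{surfaces}(i) all large $p$ satisfy $\ell_p>2r$. Theorem \ref{einstein} gives the Einstein metric $g$, and Proposition \ref{symplectic} gives the self-dual form.

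The map $\iota$ is a $G$-equivariant, orientation reversing isometry between the approximate metrics on $\cO_p(m_-,m_+)$ and $\cO_p(m_+,m_-)$. Applying Proposition \ref{symplectic} to $\iota^\star g$ gives the anti-self-dual form.
\end{proof}

\section{The topology of the finite covers}\label{top}
The projection $\pr_1:\cO\to\Sigma$ is a submersion in the orbifold charts. It is thus a bundle, whose fibre $F_0$ over a base point $z$ is the surface $\Sigma$ with cone points of orders $m_+$ and $m_-$ at $z$ and $\sigma z$. The orbifold fundamental groups form an exact sequence
$$1\to\Lambda\to\Pi\to\pi_1(\Sigma)\to1,$$
where $\Pi=\pi_1^{\mathrm{orb}}(\cO)$, and $\Lambda=\pi_1^{\mathrm{orb}}(F_0)$ is a cocompact Fuchsian group.

\begin{lema}\label{cover}
The orbifold $\cO$ has a finite regular cover $X$ which is a manifold. Every such $X$ is a bundle $F\to X\to B$ of closed oriented surfaces of genus at least two. Here $\kappa:B\to\Sigma$ is a finite cover and $F\to F_0$ is a finite regular cover. The monodromy of the bundle commutes, in the mapping class group of $F$, with the deck group $A$ of $F\to F_0$.
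\end{lema}
\begin{proof}
The group $\Lambda$ is finitely generated, residually finite and has trivial centre. For each non-trivial element $\gamma$ of the two cone groups, choose $\gamma'\in\Lambda$ with $[\gamma,\gamma']\neq1$. Then choose a characteristic subgroup $\Lambda'\subset\Lambda$ of finite index which contains none of these finitely many commutators. The kernel of $\Pi\to\mathrm{Aut}(\Lambda/\Lambda')$ is normal of finite index and meets the local groups of $\cO$ trivially. It therefore defines a manifold cover.

Now let $\Pi_0\subset\Pi$ be any normal subgroup of finite index which defines a manifold $X$. The map $X\to\Sigma$ is a proper submersion. It factors as a bundle with connected fibre $F$ over a finite cover $B$ of $\Sigma$. We have $\pi_1(F)=\Pi_0\cap\Lambda$ and $A=\Lambda/\pi_1(F)$. The last claim follows from $[\Pi_0,\Lambda]\subseteq\Pi_0\cap\Lambda$.
\end{proof}

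\subsection{Obstruction to complex structures}
We write $\cT$ for Teichm\"uller spaces, and use three known results.
\begin{itemize}
\item[(T1)] Let $S$ be a compact complex surface whose fundamental group is an extension $1\to\pi_1(F)\to\pi_1(S)\to\pi_1(B)\to1$, with $F,B$ closed orientable surfaces of genus at least two. If $\chi(S)=\chi(F)\chi(B)$, then the extension is induced by a holomorphic submersion $S\to B$, for some complex structure on $B$. See \cite[Proposition 1]{Kot} and also \cite{Hil}.
\item[(T2)] Let $B$ be a closed Riemann surface with universal cover $\tilde B$. Two non-constant holomorphic maps $\tilde B\to\cT(F)$ which are equivariant for the same homomorphism from $\pi_1(B)$ to the mapping class group coincide \cite{IS}.
\item[(T3)] The fibre of the holomorphic forgetful map $\cT(\Sigma,z)\to\cT(\Sigma)$ over a Riemann surface $C$ is biholomorphic to the universal cover of $C$. The point-pushing subgroup $\pi_1(\Sigma,z)$ acts on it by deck transformations \cite{Bers}.
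\end{itemize}

\begin{pro}\label{noncomplex}
No finite manifold cover of $\cO$ is homotopy equivalent to a compact complex surface.
\end{pro}
\begin{proof}
Suppose that such a cover $X$ is homotopy equivalent to a compact complex surface $S$. After passing to finite covers of both, we may assume that $X$ is as in Lemma \ref{cover}. By (T1), $S$ is a holomorphic family of curves over $B$. The monodromy of a surface bundle is determined by the extension of fundamental groups, so $S$ and $X$ have the same monodromy.

Orient $B$ and $F$ by the complex structure of $S$, and orient $F_0$ accordingly. The classifying map $f:\tilde B\to\cT(F)$ is holomorphic and equivariant.

The fixed locus $\cT(F)^A$ is biholomorphic to $\cT(F_0)=\cT(\Sigma,z,\sigma z)$. The group $\pi_1(B)$ acts on it through the monodromy of $\cO\to\Sigma$. By the definition of $D_\pm$, a loop $\gamma$ acts by pushing $z$ along $\kappa(\gamma)$ and $\sigma z$ along $\sigma\kappa(\gamma)$. In particular, (T3) shows that the monodromy group is infinite. Since point stabilisers in $\cT(F)$ are finite, $f$ is not constant.

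For $a\in A$ the map $a\circ f$ is equivariant for the same monodromy, by Lemma \ref{cover}. Hence $a\circ f=f$ by (T2), and $f$ takes values in $\cT(\Sigma,z,\sigma z)$.

Forgetting both marked points gives a $\pi_1(B)$-invariant holomorphic map $\tilde B\to\cT(\Sigma)$. It is constant, because $B$ is compact and $\cT(\Sigma)$ is a bounded domain. Let $C$ be its value.

Now forget one marked point at a time. By (T3) we obtain two holomorphic maps $B\to C$, which induce $\kappa_\star$ and $(\sigma\circ\kappa)_\star$ on fundamental groups. They are therefore homotopic to $\kappa$ and to $\sigma\circ\kappa$. Their degrees are non-zero and have opposite signs, since $\sigma$ reverses the orientation. This is impossible, as a holomorphic map between closed Riemann surfaces has non-negative degree.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $p$ be as in Theorem \ref{main-orb}, and let $X\to\cO$ be a cover of degree $d$ as in Lemma \ref{cover}. The Einstein metric and the two forms pull back to smooth tensors on $X$, which gives (ii). Part (iii) is Proposition \ref{noncomplex}.

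Suppose that the restricted holonomy group of $g$ is a proper subgroup of $\mathrm{SO}(4)$. Since $\ric^g=-g$, the theorems of de Rham and Berger leave only $\mathrm{U}(2)$ and $\mathrm{U}(1)\times\mathrm{U}(1)$, for one of the two orientations. In both cases the universal cover has a finite, non-empty set of parallel orthogonal complex structures. A finite cover of $X$ is then K\"ahler, contrary to (iii). This proves (i).

In the product orientation $D_\pm\cdot D_\pm=\pm\chi(\Sigma)$, and $\Sigma\times\Sigma$ has signature zero. The signature formula for branched covers \cite{Hir,Kaw} gives
$$\tau(X)=-\frac d3\sum_\pm\big(1-m_\pm^{-2}\big)D_\pm\cdot D_\pm=\frac d3\,|\chi(\Sigma)|\,\big(m_-^{-2}-m_+^{-2}\big).$$
This vanishes exactly when $m_+=m_-$, which gives (iv) and the final assertion of the theorem. Finally
$$\chi(X)=d\,|\chi(\Sigma)|\,\big(|\chi(\Sigma)|+2-m_+^{-1}-m_-^{-1}\big).$$
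For fixed $m_+\neq m_-$, the commensurability invariant $|\tau(X)|/\chi(X)$ is therefore positive and tends to zero as $p\to\infty$. So infinitely many commensurability classes occur.\qed

\end{document}
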